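\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}^{d}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\bar\eta}
\newcommand{\en}[1]{\|#1\|_{*}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Optimal hydrodynamic rate and non-equilibrium fluctuations for weakly asymmetric exclusion in crystal lattices of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We refine Tanaka's hydrodynamic limit for weakly asymmetric simple exclusion in crystal lattices to a functional central limit theorem, valid in every dimension $d$, for continuous external fields and measurable initial profiles.
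For smooth data and product initial laws we show that the hydrodynamic limit holds at the optimal rate $N^{-\min(d/2,2)}$.
Even on $\mathbb{Z}^{d}$, the fluctuation limit for this model had been obtained only for $d\le3$.
The main tool is a Poincar\'e inequality for the law of the process at a fixed time, which holds on any finite graph.
\end{abstract}

\section{Introduction}

This paper determines the size and the law of the error in the hydrodynamic limit of the weakly asymmetric simple exclusion process on a crystal lattice.
Such a lattice is a graph with a free cocompact action of $\mathbb{Z}^{d}$; the hexagonal, Kagom\'e and diamond lattices are examples.
Extending the work of Kipnis, Olla and Varadhan \cite{KOV}, Tanaka \cite[Theorem 3.1]{T} mapped the periodic quotient of side $N$ into a flat torus by a discrete harmonic map.
He proved that the empirical density converges in probability to the solution of
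\begin{equation}\label{pde}
\partial_{t}\rho=\nabla\cdot\D\bigl(\nabla\rho-2\chi(\rho)F\bigr),\qquad \chi(\rho)=\rho(1-\rho).
\end{equation}
There $\D$ is determined by the harmonic map, and the field is a gradient $F=\nabla H$ with $H\in C^{1,2}$.
His theorem has no rate and does not describe the fluctuations.

We prove two results, both for every crystal lattice and every $d\ge1$.
\begin{itemize}
\item Under Tanaka's hypothesis on the initial law, and for any continuous field $F$, the density fluctuates around its conditional mean given the initial configuration on the scale $N^{-d/2}$.
The rescaled fluctuations converge in path space to an Ornstein--Uhlenbeck process.
For a class of initial laws containing the product measures, we also treat centering by the unconditional mean (Theorem \ref{main}).
\item For smooth data and product initial laws, the mean density is within $O(\epsilon_{N})$ of $\rho$, where
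\begin{equation}\label{eps}
\epsilon_{N}=N^{-1}\ \ (d=1),\qquad N^{-2}\log N\ \ (d=2),\qquad N^{-2}\ \ (d\ge3).
\end{equation}
The total error is then $O(N^{-\min(d/2,2)})$, and this exponent is optimal (Theorem \ref{rate}).
\end{itemize}

The closest earlier work is that of Jara and Menezes \cite{JM}, who treat this model on $\mathbb{Z}^{d}$ with a smooth field and a smooth profile bounded away from $0$ and $1$.
They bound the relative entropy with respect to local equilibrium by $CN^{d}\epsilon_{N}$.
From this they obtain the rate $\sqrt{\epsilon_{N}}$, which is $N^{-1}$ for $d\ge3$, and the fluctuation limit for $d\le3$.
The restriction on $d$ arises because the entropy has to be $o(N^{d/2})$ to resolve the fluctuations.
Recently Landim and Sethuraman \cite{LS} proved the fluctuation limit for symmetric gradient speed-change models, again for $d\le3$, and listed the extension to $d\ge4$ as an open problem.
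We remove the restriction for the weakly asymmetric model.
We do not treat speed-change models, and our hypotheses on the initial law differ from the entropy hypotheses of \cite{JM,LS}.

Our proof does not compare the process with a reference measure.
A calculation on one edge shows that weakly asymmetric exclusion propagates a Poincar\'e inequality for the single-site derivatives, with a constant independent of $N$.
This gives variance bounds of the right order for linear and quadratic polynomials in the occupation variables.
With these bounds, a resolvent equation for one or two symmetric particles yields a replacement theorem on the scale of the fluctuations.
The same bounds close the hierarchy of correlation functions at the third level, which gives the rate.

We now describe other related work and the origin of the methods.
Fluctuations of the one-dimensional weakly asymmetric process were obtained in \cite{DPS,DG}, and those of the symmetric process on $\mathbb{Z}^{d}$, where duality is available, in \cite{R}.
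For symmetric dynamics, Tanaka's law of large numbers was extended to periodic weights and general periodic realizations by Guan \cite{G}, and to random environments by Faggionato \cite{F}.
Rates for non-gradient exclusion are studied in \cite{FGW}.
The deduction of a Poincar\'e inequality from a commutation estimate follows the Bakry--\'Emery scheme \cite{BGL}.
Poincar\'e inequalities have been used for fluctuations of mean-field systems in \cite{D,SY}.
Our replacement theorem is a form of the Boltzmann--Gibbs principle of Brox and Rost \cite{BR}, and its proof uses a resolvent and a martingale in the manner of Kipnis and Varadhan \cite{KV}.
The correlation functions are versions of the $v$-functions of \cite{DP}.
Lemma \ref{trace} plays the role of the flow lemma of \cite{JM}, and as in \cite{JM} we identify the limit through the backward equation.

Section \ref{s:lattice} fixes the geometric notation and Section \ref{s:results} states the results.
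Section \ref{s:repl} contains the Poincar\'e inequality and the replacement theorem.
The two theorems are proved in Sections \ref{s:main} and \ref{s:rate}.
Appendix A contains a discrete trace inequality, and Appendix B collects the facts we need on parabolic equations.

{\it Notation.}
We fix $T>0$ and take $N$ large.
The letter $C$ denotes constants independent of $N$.
The symbols $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$ and are uniform in times, vertices, edges and configurations.

\section{Crystal lattices and their harmonic realizations}\label{s:lattice}

Let $X=(V,E)$ be a connected, locally finite graph on which $\Gamma\cong\mathbb{Z}^{d}$ acts freely with finite quotient $X_{0}=(V_{0},E_{0})$.
Edges are oriented: $e$ has origin $oe$, terminus $te$ and reversal $\bar e$.
We allow $\Gamma$-invariant weights $c(e)=c(\bar e)>0$; in \cite{T} they equal $1$.
Loops of $X$ do not affect an exclusion process, and parallel edges can be merged by adding their weights.
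So we assume that $X$ is simple, although $X_{0}$ need not be.

Fix an isomorphism $\phi$ of $\Gamma$ onto a lattice of $\mathbb{R}^{d}$ and a periodic harmonic map $\Phi:V\to\mathbb{R}^{d}$, as in \cite{KS}.
This means that $\Phi(\sigma x)=\Phi(x)+\phi(\sigma)$ and that the vectors $\bv(e)=\Phi(te)-\Phi(oe)$ satisfy
\begin{equation}\label{harm}
\sum_{e:\,oe=x}c(e)\bv(e)=0\qquad(x\in V).
\end{equation}
Put $\partial_{e}=\bv(e)\cdot\nabla$, and define the positive definite matrix
$$
\D=\frac{1}{4|V_{0}|}\sum_{e\in E_{0}}c(e)\,\bv(e)\otimes\bv(e).
$$

Let $X_{N}=(V_{N},E_{N})$ be the quotient of $X$ by $N\Gamma$.
It has $n=|V_{0}|N^{d}$ vertices, it is simple for large $N$, and $\Gamma_{N}=\Gamma/N\Gamma$ acts freely on it.
The map $\Phi/N$ induces $\Phi_{N}:V_{N}\to\T=\mathbb{R}^{d}/\phi(\Gamma)$.
We write $du$ for the normalized Lebesgue measure on $\T$, and $J^{N}=J\circ\Phi_{N}$ for a function $J$ on $\T$.
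The image of $x$ in $V_{0}$ is $[x]$, and the midpoint of $e\in E_{N}$ is $z_{e}=\Phi_{N}(oe)+\bv(e)/2N$.
The translates of a fixed fundamental domain partition $V_{N}$ into {\it cells}, each containing one vertex over every $i\in V_{0}$.

We write $e=(x,y)$ if $oe=x$ and $te=y$, and we also regard $e$ as the set $\{x,y\}$.
A sum $\sum_{e}$ without further indication runs over the edges of $X_{N}$, each taken with one orientation.
Set $c_{N}(e)=N^{2}c(e)/2$ and $\nabla_{e}a=a(y)-a(x)$.
The weighted Laplacian is $\cS a(x)=\sum_{e:\,oe=x}c_{N}(e)\nabla_{e}a$.
For smooth $J$, Taylor's formula and (\ref{harm}) give
\begin{equation}\label{lap}
|\cS J^{N}|\le C\|J\|_{C^{2}},\qquad
\cS J^{N}(x)=\sum_{e:\,oe=x}\frac{c(e)}{4}\,\partial_{e}^{2}J(\Phi_{N}(x))+o(1).
\end{equation}

\section{Fluctuations and rate of convergence for exclusion processes}\label{s:results}

Let $\eta(t)$ be the Markov chain on $\{0,1\}^{V_{N}}$ with initial law $\mu^{N}$ and generator
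\begin{equation}\label{gen}
L_{t}G(\eta)=\sum_{e\in E_{N}}r_{e}(t)\,\eta_{oe}(1-\eta_{te})\bigl(G(\eta^{e})-G(\eta)\bigr),
\end{equation}
where $\eta^{e}$ is $\eta$ with the values at the two ends of $e$ exchanged.
The rates, which include the diffusive time scaling, are
\begin{equation}\label{rates}
r_{e}(t)=c_{N}(e)\Bigl(1+\frac{b_{e}(t)}{N}\Bigr),\qquad b_{e}(t)=F(t,z_{e})\cdot\bv(e)+o(1).
\end{equation}
Here $F:[0,T]\times\T\to\mathbb{R}^{d}$ and the functions $b_{e}$ are continuous.

The empirical density is given by $\langle J,\xi_{N}(t)\rangle=n^{-1}\sum_{x}J^{N}(x)\eta_{x}(t)$.
We say that $\mu^{N}$ is {\it associated with} a measurable profile $\rho_{0}:\T\to[0,1]$ if $\langle J,\xi_{N}(0)\rangle\to\int J\rho_{0}\,du$ in probability for all continuous $J$.
We denote by $\rho$ the unique weak solution of (\ref{pde}) with initial value $\rho_{0}$ (see Appendix B).
The two fluctuation fields are
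\begin{align*}
Y^{N}_{t}(J)&=n^{-1/2}\sum_{x}J^{N}(x)\bigl(\eta_{x}(t)-\E\,\eta_{x}(t)\bigr),\\
\widehat Y^{N}_{t}(J)&=n^{-1/2}\sum_{x}J^{N}(x)\bigl(\eta_{x}(t)-\E[\eta_{x}(t)\mid\eta(0)]\bigr).
\end{align*}

Let $D_{x}G=G|_{\eta_{x}=1}-G|_{\eta_{x}=0}$ and $|DG|^{2}=\sum_{x}(D_{x}G)^{2}$.
We say that the initial laws satisfy (P) if there is $K\ge1/2$, independent of $N$, such that
\begin{equation}
\Var_{\mu^{N}}(G)\le K\,\E_{\mu^{N}}|DG|^{2}\qquad\text{for all }G.\tag{P}
\end{equation}
By the Efron--Stein inequality this holds for all product measures, and in particular for all point masses.

The limit process solves
\begin{equation}\label{spde}
\partial_{t}Y=\nabla\cdot\D\bigl(\nabla Y-2(1-2\rho)FY\bigr)-\nabla\cdot\bigl(\sqrt{2\chi(\rho)}\,\D^{1/2}\dot{\mathcal W}\bigr),
\end{equation}
where $\dot{\mathcal W}$ is an $\mathbb{R}^{d}$-valued white noise with intensity $dt\,du$, independent of $Y_{0}$.
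To be precise, put
$$
\mathcal{A}_{s}f=\nabla\cdot\D\nabla f+2(1-2\rho_{s})F_{s}\cdot\D\nabla f.
$$
For smooth $J$, let $f=f^{t,J}$ solve $(\partial_{s}+\mathcal{A}_{s})f=0$ on $[0,t]$ with $f_{t}=J$ (see Appendix B).
Then (\ref{spde}) means
\begin{equation}\label{mild}
Y_{t}(J)=Y_{0}(f_{0})+\int_{0}^{t}\!\int_{\T}\sqrt{2\chi(\rho_{s})}\;\D^{1/2}\nabla f_{s}\cdot\dot{\mathcal W}(ds\,du).
\end{equation}
In the theorem below, (P) and Fatou's lemma give $\E Y_{0}(J)^{2}\le K\|J\|_{L^{2}}^{2}$, so $Y_{0}(f_{0})$ is defined by continuity.

\begin{thm}\label{main}
Let $d\ge1$ and $\alpha>d/2+2$.
Assume (\ref{rates}), and let $\mu^{N}$ be associated with a measurable $\rho_{0}:\T\to[0,1]$.
\begin{enumerate}
\item[(i)] For $t\le T$ and continuous $J$, $\langle J,\xi_{N}(t)\rangle\to\int J\rho_{t}\,du$ in probability.
\item[(ii)] $\widehat Y^{N}$ converges in law in the Skorohod space $D([0,T],H^{-\alpha}(\T))$ to the solution of (\ref{spde}) with $Y_{0}=0$.
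\item[(iii)] If (P) holds, then $\Var\langle J,\xi_{N}(t)\rangle\le C\|J\|_{\infty}^{2}N^{-d}$ for $t\le T$.
If moreover $Y^{N}_{0}\to Y_{0}$ in law in $H^{-\alpha}(\T)$, then $Y^{N}$ converges in law in $D([0,T],H^{-\alpha}(\T))$ to the solution of (\ref{spde}) starting from $Y_{0}$.
\end{enumerate}
\end{thm}

A rate of convergence requires a quantitative form of (\ref{rates}):
\begin{equation}\label{rates2}
b_{e}-b_{\bar e}=2F(t,z_{e})\cdot\bv(e)+O(N^{-2}),\qquad b_{e}+b_{\bar e}=O(N^{-1}).
\end{equation}

\begin{thm}\label{rate}
Let $d\ge1$, let $F$ and $\rho_{0}:\T\to[0,1]$ be smooth, and assume (\ref{rates2}).
Let $\mu^{N}$ be the product measure with densities $\rho_{0}^{N}(x)$.
Then, with $\epsilon_{N}$ as in (\ref{eps}),
\begin{equation}\label{bias}
\sup_{t\le T}\frac1n\sum_{x}\bigl(\E\,\eta_{x}(t)-\rho_{t}^{N}(x)\bigr)^{2}
+\int_{0}^{T}\frac1n\sum_{e}\Cov\bigl(\eta_{oe}(t),\eta_{te}(t)\bigr)^{2}dt\le C\epsilon_{N}^{2}.
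\end{equation}
Consequently, for all bounded $J$ and all $t\le T$,
\begin{equation}\label{error}
\Bigl(\E\Bigl|\langle J,\xi_{N}(t)\rangle-\frac1n\sum_{x}J^{N}(x)\rho_{t}^{N}(x)\Bigr|^{2}\Bigr)^{1/2}\le C\|J\|_{\infty}N^{-\min(d/2,\,2)}.
\end{equation}
\end{thm}

For smooth $J$ the sum in (\ref{error}) may be replaced by $\int J\rho_{t}\,du$, with a constant depending on $J$, since each $\Gamma_{N}$-orbit is mapped onto a regular grid.
For $d\le3$ we have $N^{d/2}\epsilon_{N}\to0$, so in the setting of Theorem \ref{rate} the field $Y^{N}$ may be centered at $\rho$.

\medskip
{\it Examples}
\begin{enumerate}
\item The model of \cite{T} has $c=1$ and $b_{e}=N(\exp(\nabla_{e}H_{t}^{N})-1)$.
It satisfies (\ref{rates}) with $F=\nabla H$, and (\ref{rates2}) if $H$ is smooth.
Thus part (i) contains the main theorem of \cite{T}, and part (ii) holds under the same hypotheses.

\item The choice $b_{e}=F(t,z_{e})\cdot\bv(e)$ satisfies both conditions.
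On $\mathbb{Z}^{d}$ with $c=2$ it is the model of \cite{JM}.
A constant $F\ne0$, which is excluded in \cite{T}, gives the viscous Burgers equation on any crystal lattice.

\item The exponent in (\ref{error}) cannot be improved in any dimension.
Take $\mathbb{Z}^{d}$, $c=1$ and $b_{e}=0$.
For $\rho_{0}=1/2$ the process is stationary and the error is of order $N^{-d/2}$.
For $\rho_{0}(u)=(1+\cos2\pi u_{1})/2$ we have
$$
\E\,\eta_{x}(t)=\tfrac12+\tfrac12e^{-tN^{2}(1-\cos(2\pi/N))}\cos(2\pi x_{1}/N),
$$
whereas the exponent for $\rho$ is $-2\pi^{2}t$.
With $J=\cos2\pi u_{1}$ and $t>0$, the bias is of exact order $N^{-2}$.
In particular, for $d\ge4$ the fluctuation field cannot in general be centered at $\rho$.
\end{enumerate}

\section{Replacement theorem for fluctuations}\label{s:repl}

We assume (\ref{rates}) and (P) throughout this section.

\subsection{Polynomials in the occupation variables}

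Expectations, variances and covariances of functions of $\eta$ refer to the law of $\eta(t)$, and $t$ is often omitted.
Put
$$
m_{x}=\E\,\eta_{x},\qquad \be_{x}=\eta_{x}-m_{x},\qquad \be_{A}=\prod_{x\in A}\be_{x}.
$$
For a function $g_{e}$ of $(\eta_{oe},\eta_{te})$ we write $\bar g_{e}=g_{e}-\E g_{e}$.

A {\it kernel of degree} $k$ is a real function $a$ on the $k$-element subsets of $V_{N}$; only $k\le3$ will occur.
Norms and inner products of kernels refer to counting measure.
For $e=(x,y)$, the notation $A\perp e$ means that $A$ has $k-1$ elements and is disjoint from $e$.
In that case we put $\nabla_{e}a(A)=a(A\cup\{y\})-a(A\cup\{x\})$.
Define
$$
Q_{t}(a)=\sum_{A}a(A)\be_{A},\qquad
\cE(a)=\sum_{e}\sum_{A\perp e}c_{N}(e)\,\nabla_{e}a(A)^{2},\qquad
\cT(a)=\sum_{e}\sum_{A\supset e}a(A)^{2}.
$$
Let $\cS$ be the symmetric operator with $\langle a,-\cS a\rangle=\cE(a)$.
It is the generator of $k$ symmetric exclusion particles, and for $k=1$ it is the Laplacian of Section \ref{s:lattice}.

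We call a kernel $g$ of degree one {\it balanced} if its sum over every cell is zero.
Any two vertices of a cell are joined by a path of bounded length.
Hence, for balanced $g$,
\begin{equation}\label{balanced}
|\langle g,a\rangle|\le C\|g\|_{\infty}N^{-1}\sqrt{n\,\cE(a)}.
\end{equation}

The first part of the next theorem averages out the local structure of the crystal.
The second part linearizes the drift.

\begin{thm}[Replacement theorem]\label{BG}
Let $0\le t_{1}\le t_{2}\le T$, and let $g$ be a kernel with $\|g\|_{\infty}\le1$.
\begin{enumerate}
\item[(a)] If $g$ has degree one and is balanced, then $\Var\int_{t_{1}}^{t_{2}}Q_{t}(g)\,dt\le CnN^{-2}$.
\item[(b)] If $g$ has degree two and is supported on edges, then $\Var\int_{t_{1}}^{t_{2}}Q_{t}(g)\,dt\le CnN^{-2/3}$.
\end{enumerate}
\end{thm}

\subsection{The Poincar\'e inequality}

The current through $e=(x,y)$ is
$$
W_{e}=r_{e}\eta_{x}(1-\eta_{y})-r_{\bar e}\eta_{y}(1-\eta_{x}).
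$$
Let $\delta_{e}G=G|_{(\eta_{x},\eta_{y})=(0,1)}-G|_{(\eta_{x},\eta_{y})=(1,0)}$.
Then $L_{t}=\sum_{e}L_{e}$ with $L_{e}G=W_{e}\delta_{e}G$, and
\begin{equation}\label{carre}
\mathcal{C}_{t}(G):=L_{t}G^{2}-2GL_{t}G=\sum_{e}|W_{e}|(\delta_{e}G)^{2}.
\end{equation}

\begin{pro}\label{poincare}
Consider the exclusion process (\ref{gen}) on any finite simple graph, with positive rates continuous in time.
Put
$$
\kappa=\sup_{t\le T}\,\max_{x}\sum_{e:\,oe=x}\frac{(r_{e}-r_{\bar e})^{2}}{2(r_{e}+r_{\bar e})}.
$$
If the initial law satisfies the inequality (P) with $K\ge1/2$, then for all $G$ and all $t\le T$,
$$
\Var G(\eta(t))\le Ke^{\kappa t}\,\E|DG|^{2}(\eta(t)).
$$
\end{pro}

\begin{proof}
We first prove the pointwise inequality
\begin{equation}\label{commute}
L_{t}|DG|^{2}-2\sum_{z}D_{z}G\,D_{z}L_{t}G\ \ge\ 2\,\mathcal{C}_{t}(G)-\kappa|DG|^{2}.
\end{equation}
The left side is $\sum_{e}\sum_{z}I_{e,z}$, where $I_{e,z}=L_{e}(D_{z}G)^{2}-2D_{z}G\,D_{z}L_{e}G$.
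If $z\notin e$, then $D_{z}$ commutes with $L_{e}$, and so $I_{e,z}=|W_{e}|(\delta_{e}D_{z}G)^{2}\ge0$.

It remains to compute $I=I_{e,x}+I_{e,y}$ for $e=(x,y)$.
Freeze the other coordinates and put $p=r_{e}$, $q=r_{\bar e}$, $\delta=\delta_{e}G$.
At $(\eta_{x},\eta_{y})=(0,0),(1,0),(0,1),(1,1)$ the function $L_{e}G$ takes the values $0,\ p\delta,\ -q\delta,\ 0$.
Write $a_{1}=D_{x}G$ and $a_{2}=D_{y}G$, evaluated at the configuration under consideration.

At $(1,0)$ the jump changes $(a_{1},a_{2})$ into $(a_{2}-\delta,a_{1}+\delta)$.
Therefore
$$
I=p\bigl[(a_{2}-\delta)^{2}+(a_{1}+\delta)^{2}-a_{1}^{2}-a_{2}^{2}\bigr]-2a_{1}p\delta+2a_{2}p\delta=2p\delta^{2}.
$$
By symmetry $I=2q\delta^{2}$ at $(0,1)$.
At $(0,0)$ and at $(1,1)$ we have $a_{2}-a_{1}=\delta$, and respectively
\begin{align*}
I&=-2a_{1}p\delta+2a_{2}q\delta=(p+q)\delta^{2}-(p-q)(a_{1}+a_{2})\delta,\\
I&=-2a_{1}q\delta+2a_{2}p\delta=(p+q)\delta^{2}+(p-q)(a_{1}+a_{2})\delta.
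\end{align*}
Both are at least $-(p-q)^{2}(a_{1}+a_{2})^{2}/(4(p+q))$.
Thus in all four cases
$$
I\ge2|W_{e}|\delta^{2}-\frac{(p-q)^{2}}{2(p+q)}\,(a_{1}^{2}+a_{2}^{2}),
$$
and summing over $e$ proves (\ref{commute}).

Now let $G_{s}(\zeta)=\E[G(\eta(t))\mid\eta(s)=\zeta]$, so that $\partial_{s}G_{s}=-L_{s}G_{s}$.
Put $U(s)=\Var G_{s}(\eta(s))$ and $Z(s)=e^{\kappa s}\E|DG_{s}|^{2}(\eta(s))$.
Then $U'=\E\,\mathcal{C}_{s}(G_{s})\ge0$, and (\ref{commute}) gives $Z'\ge2U'$.
Since $K\ge1/2$, the function $KZ-U$ is nondecreasing.
It is nonnegative at $s=0$ by (P), and hence also at $s=t$.
\end{proof}

Under (\ref{rates}) we have $r_{e}-r_{\bar e}=O(N)$ and $r_{e}\ge N^{2}/C$, so $\kappa\le C$.

\begin{lem}\label{variance}
Let $g_{e}$ be functions of $(\eta_{oe},\eta_{te})$, and let $k\in\{1,2\}$.
The following bounds hold uniformly in $t\le T$.
\begin{enumerate}
\item[(a)] $\Var\sum_{e}g_{e}\le C\sum_{e}\|g_{e}\|_{\infty}^{2}$.
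\item[(b)] $\Var Q_{t}(a)\le C\|a\|^{2}$ for every kernel $a$ of degree $k$.
\item[(c)] If $\|g_{e}\|_{\infty}\le1$, then $\Var\sum_{e}\sum_{z\notin e}a_{e,z}\,\bar g_{e}\be_{z}\le C\sum_{e,z}a_{e,z}^{2}$ for all real $a_{e,z}$.
\item[(d)] $\sum_{|A|=k}\Cov(G,\be_{A})^{2}\le C\Var G$ for every $G$.
\end{enumerate}
\end{lem}

\begin{proof}
The degrees of $X_{N}$ are bounded, so (a) and the case $k=1$ of (b) follow directly from Proposition \ref{poincare}.
For $k=2$, the derivative $D_{x}Q_{t}(a)=\sum_{z\ne x}a(\{x,z\})\be_{z}$ has mean zero.
By the case $k=1$ its second moment is at most $C\sum_{z}a(\{x,z\})^{2}$.
Sum over $x$ and apply the proposition again.

In (c), the derivative at $x$ is
$$
\sum_{e\ni x}D_{x}g_{e}\sum_{z\notin e}a_{e,z}\be_{z}+\sum_{e\not\ni x}a_{e,x}\bar g_{e}.
$$
By (a) and (b) its second moment is at most $C\sum_{e\ni x}\sum_{z}a_{e,z}^{2}+C\sum_{e}a_{e,x}^{2}$, and we conclude in the same way.

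For (d), take $a(A)=\Cov(G,\be_{A})$.
Then $\|a\|^{2}=\Cov(G,Q_{t}(a))\le C(\Var G)^{1/2}\|a\|$ by (b).
\end{proof}

\subsection{The evolution of polynomials}

For $e=(x,y)$ put $q_{e}=\eta_{x}+\eta_{y}-2\eta_{x}\eta_{y}$.
Then
\begin{equation}\label{current}
W_{e}=-c_{N}(e)\nabla_{e}\eta+Nh_{e},\qquad
h_{e}=\frac{c(e)}{4}\bigl[(b_{e}-b_{\bar e})q_{e}-(b_{e}+b_{\bar e})\nabla_{e}\eta\bigr].
\end{equation}
The functions $h_{e}$ are bounded, and by (\ref{rates})
\begin{equation}\label{hlimit}
h_{e}=\tfrac12c(e)\,F(t,z_{e})\cdot\bv(e)\,q_{e}+o(1),\qquad |W_{e}|=\bigl(c_{N}(e)+O(N)\bigr)q_{e}.
\end{equation}
Let $j_{e}=\E W_{e}$, so that $\partial_{t}m_{x}=-\sum_{e:\,oe=x}j_{e}$.
Define
$$
B_{e}=W_{e}\nabla_{e}m+j_{e}\nabla_{e}\be,\qquad \gamma_{e}=1+N|\nabla_{e}m|.
$$
Then $|j_{e}|+\|B_{e}\|_{\infty}\le CN\gamma_{e}$.
Moreover $\frac12\frac{d}{dt}\|m\|^{2}=\sum_{e}j_{e}\nabla_{e}m\le-\frac12\cE(m)+Cn$, and therefore
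\begin{equation}\label{menergy}
\int_{0}^{T}\Bigl(\cE(m)+\sum_{e}\gamma_{e}^{2}\Bigr)dt\le Cn.
\end{equation}

\begin{lem}\label{evolution}
For every kernel $a$ independent of time,
\begin{equation}\label{evol}
(\partial_{t}+L_{t})Q_{t}(a)=Q_{t}(\cS a)+N\sum_{e}\sum_{A\perp e}\nabla_{e}a(A)\,\bar h_{e}\be_{A}+\sum_{e}\sum_{A\supset e}a(A)B_{e}\be_{A\setminus e}.
\end{equation}
\end{lem}

\begin{proof}
We distribute $\partial_{t}$ among the edges: $e=(x,y)$ contributes $j_{e}$ to $\partial_{t}\be_{x}$ and $-j_{e}$ to $\partial_{t}\be_{y}$.
Fix $e$.
Sets disjoint from $e$ contribute nothing.
For $A\perp e$, the sets $A\cup\{x\}$ and $A\cup\{y\}$ together contribute
$$
\nabla_{e}a(A)(W_{e}-j_{e})\be_{A}=\nabla_{e}a(A)\bigl(-c_{N}(e)\nabla_{e}\be+N\bar h_{e}\bigr)\be_{A}.
$$
After summation these give the first two terms.
Since $\delta_{e}(\be_{x}\be_{y})=\nabla_{e}m$, a set $A\supset e$ contributes $a(A)B_{e}\be_{A\setminus e}$.
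\end{proof}

\subsection{The proof of Theorem \ref{BG}}

Let $\lambda\ge1$ and $a=(\lambda-\cS)^{-1}g$.
Denote the second and third terms on the right of (\ref{evol}) by $I_{t}$ and $I'_{t}$, and let $M$ be the Dynkin martingale of $Q_{t}(a)$.
Then
$$
\int_{t_{1}}^{t_{2}}Q_{t}(g)\,dt=Q_{t_{1}}(a)-Q_{t_{2}}(a)+M_{t_{2}}-M_{t_{1}}+\int_{t_{1}}^{t_{2}}\bigl(\lambda Q_{t}(a)+I_{t}+I'_{t}\bigr)dt.
$$
Put $a_{\max}=\max_{e}|a(e)|$ in degree two and $a_{\max}=0$ in degree one.
Lemma \ref{variance} gives
$$
\Var Q_{t}(a)\le C\|a\|^{2},\qquad \Var I_{t}\le C\cE(a),\qquad \Var I'_{t}\le CN^{2}a_{\max}^{2}\sum_{e}\gamma_{e}^{2}.
$$
In degree one $\delta_{e}Q_{t}(a)=\nabla_{e}a$.
In degree two $\delta_{e}Q_{t}(a)=\sum_{z\notin e}\nabla_{e}a(z)\be_{z}+a(e)\nabla_{e}m$.
By (\ref{carre}) and Lemma \ref{variance}(b), in both cases
$$
\frac{d}{dt}\E M_{t}^{2}=\E\,\mathcal{C}_{t}(Q_{t}(a))\le C\cE(a)+Ca_{\max}^{2}\cE(m).
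$$
Combining these bounds with (\ref{menergy}), we obtain
\begin{equation}\label{resolvent}
\Var\int_{t_{1}}^{t_{2}}Q_{t}(g)\,dt\le C\bigl(\lambda^{2}\|a\|^{2}+\cE(a)+nN^{2}a_{\max}^{2}\bigr).
\end{equation}
Note also that $\lambda\|a\|^{2}+\cE(a)=\langle g,a\rangle$.

In case (a), take $\lambda=1$.
Then (\ref{balanced}) gives $\|a\|^{2}+\cE(a)\le CnN^{-2}$, and the claim follows.

In case (b), the Cauchy--Schwarz inequality and Lemma \ref{trace} give
$$
\langle g,a\rangle^{2}\le Cn\,\cT(a)\le\frac{Cn}{N\sqrt\lambda}\,\langle g,a\rangle.
$$
Hence $\langle g,a\rangle\le Cn/(N\sqrt\lambda)$.
This also applies to the indicator $g^{\circ}$ of the set of edges and to $a^{\circ}=(\lambda-\cS)^{-1}g^{\circ}$, so that $\sum_{e}a^{\circ}(e)\le Cn/(N\sqrt\lambda)$.
The resolvent preserves positivity and commutes with $\Gamma_{N}$.
Thus $|a|\le a^{\circ}$, and $a^{\circ}$ is constant on each orbit of edges.
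Such an orbit has at least $N^{d}/2$ elements, and so $a_{\max}\le C/(N\sqrt\lambda)$.
The right side of (\ref{resolvent}) is therefore at most $Cn(\sqrt\lambda/N+1/\lambda)$.
Take $\lambda=N^{2/3}$.
\qed

\section{The proof of Theorem \ref{main}}\label{s:main}

Until the last paragraph of this section we assume (P), in addition to the hypotheses of the theorem.

\subsection{Convergence of the mean}

Let $\varphi$ and $\psi$ be the kernels $A\mapsto\E\,\be_{A}$ of degree two and three, respectively.
For a time-dependent kernel put
$$
\en{a}^{2}=\sup_{t\le T}\|a_{t}\|^{2}+\int_{0}^{T}\cE(a_{t})\,dt.
$$
In degrees two and three, Lemma \ref{trace} gives
\begin{equation}\label{tr}
\int_{0}^{T}\cT(a_{t})\,dt\le C\epsilon_{N}\en{a}^{2}.
\end{equation}
Take expectations in (\ref{evol}), set $a=\varphi_{t}$, and apply Young's inequality to the middle term.
Since $|\E B_{e}|=|j_{e}\nabla_{e}m|\le C\gamma_{e}^{2}$, we get
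\begin{equation}\label{phi}
\frac{d}{dt}\|\varphi\|^{2}+\cE(\varphi)\le C\sum_{e}\sum_{z\notin e}\Cov(h_{e},\eta_{z})^{2}+C\sum_{e}\gamma_{e}^{2}|\varphi(e)|.
\end{equation}
By Lemma \ref{variance}(d), both $\|\varphi\|^{2}$ and the first sum on the right are at most $Cn$.
Using $|\varphi|\le1$, (\ref{menergy}) and (\ref{tr}), we conclude that
\begin{equation}\label{rough}
\en{\varphi}^{2}\le Cn,\qquad \int_{0}^{T}\cT(\varphi)\,dt\le Cn\epsilon_{N}.
\end{equation}

Let $\Pi$ be a fundamental parallelotope of $\phi(\Gamma)$.
For $i\in V_{0}$, let $m^{N,i}_{t}$ be the step function on $\T$ that equals $m_{x}(t)$ on $\Phi_{N}(x)+\Pi/N$ whenever $[x]=i$.

\begin{lem}\label{mean}
For each $i$, $m^{N,i}\to\rho$ in $L^{2}([0,T]\times\T)$.
Moreover $\E\langle J,\xi_{N}(t)\rangle\to\int J\rho_{t}\,du$ for all $t\le T$ and all continuous $J$.
\end{lem}

\begin{proof}
Let $m^{N}$ be the average of the $m^{N,i}$ over $i$.
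By (\ref{menergy}), in the norm of $L^{2}([0,T]\times\T)$,
\begin{equation}\label{shift}
\|m^{N,i}-m^{N}\|\le C/N,\qquad \|m^{N}(\cdot,\cdot+u)-m^{N}\|\le C(|u|+1/N).
\end{equation}
For smooth $J$ we have
\begin{equation}\label{meaneq}
\frac{d}{dt}\,\frac1n\langle J^{N},m\rangle=\frac1n\langle\cS J^{N},m\rangle+\frac Nn\sum_{e}\nabla_{e}J^{N}\,\E h_{e},
\end{equation}
which is bounded by (\ref{lap}).
By the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence along which $m^{N}_{t}$ converges weakly, for every $t$, to some $\rho'_{t}$ with values in $[0,1]$.
Here $\rho'_{0}=\rho_{0}$.
The spatial convolutions of $m^{N}$ with a fixed mollifier then converge pointwise and boundedly.
Together with (\ref{shift}), this gives $m^{N,i}\to\rho'$ in $L^{2}$.

Now $\E q_{e}=m_{x}+m_{y}-2m_{x}m_{y}-2\varphi(e)$.
By (\ref{rough}), for each edge of $X_{0}$ the step function built from the values $\E q_{e}$ on its lifts converges in $L^{2}$ to $2\chi(\rho')$.
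Integrate (\ref{meaneq}) in time and pass to the limit, using (\ref{lap}), (\ref{hlimit}) and the definition of $\D$.
The result is the weak formulation (\ref{weak}) for $\rho'$.
Uniqueness of weak solutions completes the proof.
\end{proof}

\subsection{Relative compactness}

For smooth $f$ on $[0,T]\times\T$, Lemma \ref{evolution} gives
$$
Y^{N}_{t}(f_{t})=Y^{N}_{0}(f_{0})+\int_{0}^{t}\beta_{s}(f)\,ds+M^{N}_{t}(f),
$$
where $M^{N}(f)$ is a martingale and
\begin{align}
\sqrt n\,\beta_{s}(f)&=\sum_{x}(\partial_{s}+\cS)f_{s}^{N}(x)\,\be_{x}+N\sum_{e}\nabla_{e}f_{s}^{N}\,\bar h_{e},\label{drift}\\
\langle M^{N}(f)\rangle_{t}&=\frac1n\int_{0}^{t}\sum_{e}|W_{e}|(\nabla_{e}f_{s}^{N})^{2}ds.\label{bracket}
\end{align}

Let $f=J$ be independent of time.
By Lemma \ref{variance} and (\ref{lap}), $\E\beta_{s}(J)^{2}\le C\|J\|_{C^{2}}^{2}$.
The derivative of the bracket is at most $C\|J\|_{C^{1}}^{2}$.
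Hence, for stopping times $\tau$ and $\delta>0$,
$$
\E\sup_{t\le T}Y^{N}_{t}(J)^{2}\le C\|J\|_{C^{2}}^{2},\qquad
\E\bigl|Y^{N}_{(\tau+\delta)\wedge T}(J)-Y^{N}_{\tau\wedge T}(J)\bigr|^{2}\le C\delta\|J\|_{C^{2}}^{2}.
$$
By Aldous' criterion, the projection of $Y^{N}$ on finitely many Fourier modes is tight.
The modes $\ell$ with $|\ell|>R$ contribute at most $C\sum_{|\ell|>R}|\ell|^{4-2\alpha}$ to $\E\sup_{t}\|Y^{N}_{t}\|_{H^{-\alpha}}^{2}$.
Since $\alpha>d/2+2$, this tends to zero as $R\to\infty$, uniformly in $N$.
Thus $Y^{N}$ is tight in $D([0,T],H^{-\alpha})$.
Its jumps have norm $O(n^{-1/2})$, so all limit points are continuous.

\subsection{Application of the replacement theorem}

\begin{lem}\label{linear}
For smooth $f$ and $t\le T$, with $C$ independent of $f$,
$$
\limsup_{N\to\infty}\E\Bigl|\int_{0}^{t}\beta_{s}(f)\,ds\Bigr|^{2}\le C\int_{0}^{t}\|(\partial_{s}+\mathcal{A}_{s})f\|_{L^{2}}^{2}\,ds.
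$$
\end{lem}

\begin{proof}
Call a centered term negligible if its time integral has variance $o(n)$.
By Lemma \ref{variance}, a uniform change of $o(1)$ in the coefficients of (\ref{drift}) is negligible.
Insert (\ref{lap}), (\ref{hlimit}) and the identity
$$
\bar q_{e}=(1-2m_{y})\be_{x}+(1-2m_{x})\be_{y}-2\bigl(\be_{x}\be_{y}-\varphi(e)\bigr).
$$
By (\ref{menergy}), exchanging $m_{x}$ and $m_{y}$ in the first two coefficients is also negligible.
So, up to negligible terms, (\ref{drift}) equals
\begin{equation}\label{split}
\sum_{x}G_{[x]}(s,\Phi_{N}(x);m_{x})\,\be_{x}-\sum_{e}c(e)\bigl[F\cdot\bv(e)\,\partial_{e}f\bigr](s,z_{e})\bigl(\be_{x}\be_{y}-\varphi(e)\bigr),
\end{equation}
where
$$
G_{i}(s,u;\varrho)=\partial_{s}f+\sum_{e\in E_{0}:\,oe=i}\frac{c(e)}{4}\Bigl(\partial_{e}^{2}f+2(1-2\varrho)F\cdot\bv(e)\,\partial_{e}f\Bigr).
$$

Let $\tilde\rho$ be continuous on $[0,T]\times\T$, and replace the argument $m_{x}$ in (\ref{split}) by $\tilde\rho(s,\Phi_{N}(x))$.
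By Lemmas \ref{variance} and \ref{mean}, the time integral of the error has variance at most $C_{f}\,n(\|\tilde\rho-\rho\|_{L^{2}}^{2}+o(1))$.

All coefficients are now values of finitely many uniformly continuous functions.
Up to an arbitrarily small uniform error, we may freeze their time variable on the intervals of a partition independent of $N$, and their space variable on each cell.
Theorem \ref{BG}(b) then shows that the second sum in (\ref{split}) is negligible.
Theorem \ref{BG}(a) allows us to replace $G_{[x]}$ by
$$
\frac{1}{|V_{0}|}\sum_{i}G_{i}(s,u;\tilde\rho)=\partial_{s}f+\nabla\cdot\D\nabla f+2(1-2\tilde\rho)F\cdot\D\nabla f.
$$
Bound the remaining sum by Lemma \ref{variance}(b), let $N\to\infty$, and then let $\tilde\rho\to\rho$ in $L^{2}$.
\end{proof}

\begin{lem}\label{gauss}
Let $f^{1},\dots,f^{l}$ be smooth and $t_{1},\dots,t_{l}\le T$.
Put $M_{t}=\sum_{i}M^{N}_{t\wedge t_{i}}(f^{i})$ and $g_{s}=\sum_{i}1_{\{s\le t_{i}\}}f^{i}_{s}$.
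Then, in $L^{1}$,
$$
\E[e^{\mathrm{i}M_{T}}\mid\eta(0)]\to e^{-\sigma^{2}/2},\qquad
\sigma^{2}=\int_{0}^{T}\!\int_{\T}2\chi(\rho)\,\nabla g\cdot\D\nabla g\,du\,ds.
$$
\end{lem}

\begin{proof}
The bracket $\langle M\rangle_{T}$ is given by (\ref{bracket}) with $g$ in place of $f$, so it is bounded.
Its variance is $O(1/n)$ by Lemma \ref{variance}(a).
Its mean tends to $\sigma^{2}$, by (\ref{hlimit}) and the convergence of $\E q_{e}$ shown in the proof of Lemma \ref{mean}.

Let $Z_{t}=\exp(\mathrm{i}M_{t}+\langle M\rangle_{t}/2)$, which is bounded.
Let $\Delta_{e}=O(n^{-1/2}N^{-1})$ be the jump of $M$ caused by an exchange across $e$.
The drift of $Z$ is
$$
Z\sum_{e}|W_{e}|\bigl(e^{\mathrm{i}\Delta_{e}}-1-\mathrm{i}\Delta_{e}+\Delta_{e}^{2}/2\bigr)=O(n^{-1/2}N^{-1}).
$$
Therefore $\E[Z_{T}\mid\eta(0)]=1+o(1)$.
Since $\langle M\rangle_{T}\to\sigma^{2}$ in $L^{2}$, the lemma follows.
\end{proof}

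\begin{proof}[Proof of Theorem \ref{main}]
We begin with (iii).
The variance bound is Lemma \ref{variance}(b), and tightness has been shown.
It remains to identify the finite-dimensional distributions.
Fix times $t_{1},\dots,t_{l}$ and smooth $J_{1},\dots,J_{l}$.
Choose smooth $f^{i}$ within distance $\delta$ of $f^{t_{i},J_{i}}$ in the space $\mathcal{H}_{t_{i}}$ of Appendix B.
Then $(\partial_{s}+\mathcal{A}_{s})f^{i}$ and $f^{i}_{t_{i}}-J_{i}$ have $L^{2}$ norms at most $C\delta$.
By Lemmas \ref{linear} and \ref{variance}(b),
$$
\limsup_{N\to\infty}\E\Bigl|\sum_{i}\bigl(Y^{N}_{t_{i}}(J_{i})-Y^{N}_{0}(f^{i}_{0})-M^{N}_{t_{i}}(f^{i})\bigr)\Bigr|^{2}\le C\delta^{2}.
$$
By Lemma \ref{gauss},
$$
\E\exp\Bigl(\mathrm{i}\sum_{i}\bigl(Y^{N}_{0}(f^{i}_{0})+M^{N}_{t_{i}}(f^{i})\bigr)\Bigr)\to e^{-\sigma^{2}/2}\,\E\exp\Bigl(\mathrm{i}\sum_{i}Y_{0}(f^{i}_{0})\Bigr).
$$
As $\delta\to0$, the right side tends to $\E\exp(\mathrm{i}\sum_{i}Y_{t_{i}}(J_{i}))$ with $Y$ given by (\ref{mild}).
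This proves (iii).
Under (P), part (i) follows from the variance bound and Lemma \ref{mean}.

Finally we drop (P).
Since $\xi_{N}(0)\to\rho_{0}\,du$ in probability, there are sets $\Omega_{N}$ of configurations with $\mu^{N}(\Omega_{N})\to1$ on which the empirical measure converges uniformly, in a metric for weak convergence.
For any sequence $\zeta^{N}\in\Omega_{N}$, the point masses at $\zeta^{N}$ are associated with $\rho_{0}$ and satisfy (P).
For these initial laws $Y^{N}=\widehat Y^{N}$ and $Y^{N}_{0}=0$, so (i) and (ii) hold.
The limits do not depend on the sequence, so the convergence is uniform over starting points in $\Omega_{N}$.
Integrating against $\mu^{N}$ proves (i) and (ii).
\end{proof}

\section{The proof of Theorem \ref{rate}}\label{s:rate}

Here (P) holds, $\rho$ is smooth, and $\varphi$ and $\psi$ vanish at time zero.

\subsection{A corrected profile}

The function $\rho^{N}$ solves the discrete equation only after averaging over a cell, so we add a corrector, as is usual in periodic homogenization.
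Put $\mathbf{p}=-\nabla\rho+2\chi(\rho)F$, so that $\partial_{t}\rho+\nabla\cdot\D\mathbf{p}=0$.
Consider the following system for functions $\theta_{i}(t,u)$, $i\in V_{0}$:
\begin{equation}\label{cell}
\sum_{e\in E_{0}:\,oe=i}\frac{c(e)}{2}(\theta_{te}-\theta_{oe})=\partial_{t}\rho+\sum_{e\in E_{0}:\,oe=i}\frac{c(e)}{4}\,\partial_{e}(\bv(e)\cdot\mathbf{p}).
\end{equation}
The right sides sum to zero over $i$, and $X_{0}$ is connected.
Hence there is a unique solution with $\sum_{i}\theta_{i}=0$, and it is smooth.
Set
$$
\hat m_{x}=(\rho+N^{-2}\theta_{[x]})(t,\Phi_{N}(x)),\qquad w=m-\hat m.
$$

\begin{lem}\label{stability}
$\en{w}^{2}\le CnN^{-4}+C\int_{0}^{T}\cT(\varphi)\,dt$.
\end{lem}

\begin{proof}
For $e=(x,y)$ define
$$
W^{*}_{e}=\frac{c(e)}{2}\bigl[N\bv(e)\cdot\mathbf{p}-(\theta_{[y]}-\theta_{[x]})\bigr](t,z_{e}),
$$
so that $W^{*}_{\bar e}=-W^{*}_{e}$.
Evaluate the multilinear polynomial (\ref{current}) at $\hat m$ and expand around the midpoint $z_{e}$.
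We have $\nabla_{e}\rho^{N}=N^{-1}\partial_{e}\rho(z_{e})+O(N^{-3})$ and $q_{e}(\hat m)=2\chi(\rho(z_{e}))+O(N^{-2})$.
With (\ref{rates2}) this gives $W_{e}(\hat m)=W^{*}_{e}+O(N^{-1})$.
Since $\E h_{e}=h_{e}(m)+O(|\varphi(e)|)$, it follows that
\begin{equation}\label{jerror}
j_{e}-W^{*}_{e}=-c_{N}(e)\nabla_{e}w+N\,O\bigl(|w_{x}|+|w_{y}|+|\varphi(e)|+N^{-2}\bigr).
\end{equation}

Next expand $R_{x}=\partial_{t}\hat m_{x}+\sum_{e:\,oe=x}W^{*}_{e}$ around $\Phi_{N}(x)$.
The term of order $N$ vanishes by (\ref{harm}), and the term of order one vanishes by (\ref{cell}).
Thus $R_{x}=N^{-1}\omega_{[x]}(t,\Phi_{N}(x))+O(N^{-2})$, where
$$
\omega_{i}=\sum_{e\in E_{0}:\,oe=i}c(e)\Bigl[\frac1{16}\,\partial_{e}^{2}(\bv(e)\cdot\mathbf{p})-\frac14\,\partial_{e}(\theta_{te}-\theta_{oe})\Bigr].
$$
We claim that $\sum_{i}\omega_{i}=0$.
The first term in the bracket changes sign when $e$ is reversed.
For the second, reversal and (\ref{harm}) give
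$$
\sum_{e\in E_{0}}c(e)\partial_{e}\theta_{te}=-\sum_{e\in E_{0}}c(e)\partial_{e}\theta_{oe}=0.
$$
This proves the claim.
Freezing the space variable on each cell, we see that $R=N^{-1}g+O(N^{-2})$ with $g$ bounded and balanced.
By (\ref{balanced}),
$$
|\langle R,w\rangle|\le C\sqrt n\,N^{-2}\bigl(\|w\|+\cE(w)^{1/2}\bigr).
$$

Finally, $\frac12\frac{d}{dt}\|w\|^{2}=\sum_{e}(j_{e}-W^{*}_{e})\nabla_{e}w-\langle R,w\rangle$.
By (\ref{jerror}) and Young's inequality,
$$
\frac{d}{dt}\|w\|^{2}+\cE(w)\le C\bigl(\|w\|^{2}+\cT(\varphi)+nN^{-4}\bigr).
$$
Since $w=O(N^{-2})$ at time zero, Gronwall's inequality gives the result.
\end{proof}

Lemma \ref{stability} and (\ref{rough}) give a first bound on $w$.
We record it together with a consequence of $\nabla_{e}\hat m=O(1/N)$:
\begin{equation}\label{first}
\en{w}^{2}\le Cn\epsilon_{N},\qquad \gamma_{e}^{2}\le C\bigl(1+N^{2}(\nabla_{e}w)^{2}\bigr).
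\end{equation}

\subsection{The three-point estimate}

\begin{lem}\label{three}
$\en{\psi}^{2}\le Cn$.
\end{lem}

\begin{proof}
Take expectations in (\ref{evol}) and set $a=\psi_{t}$.
As for (\ref{phi}), we get
$$
\frac{d}{dt}\|\psi\|^{2}+\cE(\psi)\le C\sum_{e}\sum_{|A|=2}\Cov(h_{e},\be_{A})^{2}+2\sqrt{\cT(\psi)\,\Sigma},
\qquad \Sigma=\sum_{e}\sum_{z\notin e}(\E B_{e}\be_{z})^{2}.
$$
The first term on the right, which contains the four-point function, is at most $Cn$ by Lemma \ref{variance}(d).
By (\ref{current}),
$$
\E B_{e}\be_{z}=\bigl(j_{e}-c_{N}(e)\nabla_{e}m\bigr)\nabla_{e}\varphi(z)+N\nabla_{e}m\,\Cov(h_{e},\eta_{z}).
$$
For each $e$, Lemma \ref{variance}(d) bounds both $\sum_{z}\Cov(h_{e},\eta_{z})^{2}$ and $\sum_{z\notin e}\nabla_{e}\varphi(z)^{2}$ by $C$.
Using the second bound in (\ref{first}), we find
$$
\Sigma\le C\sum_{e}\gamma_{e}^{2}\Bigl(1+N^{2}\sum_{z\notin e}\nabla_{e}\varphi(z)^{2}\Bigr)
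\le C\Bigl(\sum_{e}\gamma_{e}^{2}+\cE(\varphi)+N^{2}\cE(w)\Bigr).
$$
By (\ref{menergy}), (\ref{rough}) and (\ref{first}), $\int_{0}^{T}\Sigma\,dt\le CnN^{2}\epsilon_{N}$.
Integrate the differential inequality and use (\ref{tr}) to obtain
$$
\en{\psi}^{2}\le Cn+C\sqrt n\,N\epsilon_{N}\en{\psi}.
$$
The lemma follows because $N\epsilon_{N}\le1$ in every dimension.
\end{proof}

\subsection{The two-point estimate}

\begin{proof}[Proof of Theorem \ref{rate}]
We return to (\ref{phi}).
For $z\notin e=(x,y)$, the covariance $\Cov(h_{e},\eta_{z})$ is a linear combination, with bounded coefficients, of $\varphi(\{x,z\})$, $\varphi(\{y,z\})$ and $\psi(\{x,y,z\})$.
Together with (\ref{first}) and $|\varphi|\le1$, this gives
$$
\frac{d}{dt}\|\varphi\|^{2}+\cE(\varphi)\le C\Bigl(\|\varphi\|^{2}+\cT(\psi)+\sqrt{n\,\cT(\varphi)}+\cE(w)\Bigr).
$$
By Gronwall's inequality, (\ref{tr}), (\ref{first}) and Lemma \ref{three},
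$$
\en{\varphi}^{2}\le Cn\epsilon_{N}+C\sqrt{n\epsilon_{N}}\,\en{\varphi}.
$$
Hence $\en{\varphi}^{2}\le Cn\epsilon_{N}$, and (\ref{tr}) gives $\int_{0}^{T}\cT(\varphi)\,dt\le Cn\epsilon_{N}^{2}$.
Lemma \ref{stability} now yields $\en{w}^{2}\le Cn\epsilon_{N}^{2}$.
As $\hat m-\rho^{N}=O(N^{-2})$, this proves (\ref{bias}).
Adding the variance bound of Lemma \ref{variance}(b), the left side of (\ref{error}) is at most $C\|J\|_{\infty}(N^{-d/2}+\epsilon_{N})$, which proves (\ref{error}).
\end{proof}

\section{Appendix A: A discrete trace inequality}

\begin{lem}\label{trace}
For kernels $a$ of degree $k\in\{2,3\}$ and all $\lambda\ge1$,
$$
\cT(a)\le C\epsilon_{N}\bigl(\|a\|^{2}+\cE(a)\bigr),\qquad
\cT(a)\le\frac{C}{N\sqrt\lambda}\bigl(\lambda\|a\|^{2}+\cE(a)\bigr).
$$
\end{lem}

\begin{proof}
Let $\epsilon(\lambda)=N^{-d}\sum_{\ell}(\lambda+|\ell|^{2})^{-1}$, the sum running over $\ell\in\mathbb{Z}^{d}\cap(-N/2,N/2]^{d}$.
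Then $\epsilon(1)\le C\epsilon_{N}$.
Using $|\ell|^{2}\ge\ell_{1}^{2}$, we also have $\epsilon(\lambda)\le C/(N\sqrt\lambda)$.
So it suffices to prove $\cT(a)\le C\epsilon(\lambda)(\lambda\|a\|^{2}+\cE(a))$.

First let $f$ have degree one.
Restrict it to an orbit of $\Gamma_{N}\cong(\mathbb{Z}/N\mathbb{Z})^{d}$, and let $\hat f$ be the unitary Fourier transform of the restriction.
A vertex is joined to its translates by the generators of $\Gamma$ by paths of bounded length.
Hence $\sum_{\ell}|\ell|^{2}|\hat f(\ell)|^{2}\le C\cE(f)$.
Fourier inversion and the Cauchy--Schwarz inequality give
\begin{equation}\label{sup}
\max_{y}f(y)^{2}\le C\epsilon(\lambda)\bigl(\lambda\|f\|^{2}+\cE(f)\bigr).
\end{equation}

Next we extend $a$ to all tuples $\mathbf{x}\in V_{N}^{k}$.
Choose distinct vertices $x'_{1},\dots,x'_{k}$ with $x'_{i}$ at graph distance at most $k$ from $x_{i}$, taking $x'_{i}=x_{i}$ if the $x_{i}$ are already distinct.
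This is possible because every ball of radius $k$ has at least $k$ vertices.
Put $A(\mathbf{x})=\{x'_{1},\dots,x'_{k}\}$ and $\tilde a(\mathbf{x})=a(A(\mathbf{x}))$.
Each set has boundedly many preimages, so $\sum_{\mathbf{x}}\tilde a(\mathbf{x})^{2}\le C\|a\|^{2}$.

Suppose that $\mathbf{y}$ is obtained from $\mathbf{x}$ by moving the last entry along an edge.
Place particle $i$ at $x'_{i}$.
For $i=1,\dots,k$ in turn, exchange the contents of $y'_{i}$ and of the current position of particle $i$.
This does not disturb the particles already placed, so it transforms $A(\mathbf{x})$ into $A(\mathbf{y})$.
Each exchange involves two vertices at bounded distance, and is thus a product of boundedly many exchanges across edges.
So $A(\mathbf{x})$ and $A(\mathbf{y})$ are joined by boundedly many exclusion moves, during which particle $i$ stays at bounded distance from $x_{i}$.
In particular, any given move is used by boundedly many pairs $(\mathbf{x},\mathbf{y})$.
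It follows that
$$
\sum_{\mathbf{z}\in V_{N}^{k-1}}\cE\bigl(\tilde a(\mathbf{z},\cdot)\bigr)\le C\cE(a).
$$

Since the degrees are bounded, $\cT(a)\le C\sum_{\mathbf{z}}\max_{y}\tilde a(\mathbf{z},y)^{2}$.
Apply (\ref{sup}) to each $\tilde a(\mathbf{z},\cdot)$ and sum over $\mathbf{z}$.
\end{proof}

\section{Appendix B: The parabolic equations}

\subsection{The hydrodynamic equation}

A weak solution of (\ref{pde}) is a measurable $\rho:[0,T]\times\T\to[0,1]$ such that, for all smooth $J$ and all $t\le T$,
\begin{equation}\label{weak}
\int(\rho_{t}-\rho_{0})J\,du=\int_{0}^{t}\!\int\bigl(\rho\,\nabla\cdot\D\nabla J+2\chi(\rho)F\cdot\D\nabla J\bigr)du\,ds.
\end{equation}
The proof of Lemma \ref{mean} constructs one.
For uniqueness, let $P_{t}$ be the semigroup generated by $\nabla\cdot\D\nabla$.
Taking Fourier modes in (\ref{weak}) gives
$$
\rho_{t}=P_{t}\rho_{0}-2\int_{0}^{t}\nabla\cdot P_{t-s}\bigl(\chi(\rho_{s})\D F_{s}\bigr)ds.
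$$
Two solutions with the same initial value therefore satisfy
$$
\|\rho_{t}-\rho'_{t}\|_{L^{2}}\le C\int_{0}^{t}(t-s)^{-1/2}\|\rho_{s}-\rho'_{s}\|_{L^{2}}\,ds,
$$
and so they coincide.

If $F$ and $\rho_{0}$ are smooth, the semilinear equation (\ref{pde}) has a smooth solution for as long as that solution stays bounded \cite[Chapter V]{LSU}.
The constants $0$ and $1$ are solutions, so the comparison principle keeps it in $[0,1]$.
Hence the weak solution is smooth on $[0,T]\times\T$.

\subsection{The backward equation}

For $t>0$ let $\mathcal{H}_{t}=H^{1}(0,t;L^{2}(\T))\cap L^{2}(0,t;H^{2}(\T))$.
Smooth functions are dense in $\mathcal{H}_{t}$, and $\mathcal{H}_{t}$ embeds continuously in $C([0,t];L^{2})$.
The operator $\mathcal{A}_{s}$ has a constant elliptic principal part and bounded measurable first-order coefficients.
Thus $\partial_{s}+\mathcal{A}_{s}$ is bounded from $\mathcal{H}_{t}$ to $L^{2}([0,t]\times\T)$.
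By the linear $L^{2}$ theory \cite[Chapter III]{LSU}, for each smooth $J$ there is exactly one $f^{t,J}\in\mathcal{H}_{t}$ with $(\partial_{s}+\mathcal{A}_{s})f^{t,J}=0$ and $f^{t,J}_{t}=J$.
For $t=0$ we put $f^{0,J}=J$, and no approximation is needed in Section \ref{s:main}.

\begin{thebibliography}{99}

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, {\it Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{BR} T. Brox, H. Rost, Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities, Ann. Probab. 12 (1984).

\bibitem{DP} A. De Masi, E. Presutti, {\it Mathematical Methods for Hydrodynamic Limits}, Lecture Notes in Math. 1501, Springer, 1991.

\bibitem{DPS} A. De Masi, E. Presutti, E. Scacciatelli, The weakly asymmetric simple exclusion process, Ann. Inst. H. Poincar\'e Probab. Statist. 25 (1989).

\bibitem{DG} P. Dittrich, J. G\"artner, A central limit theorem for the weakly asymmetric simple exclusion process, Math. Nachr. 151 (1991).

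\bibitem{D} M. Duerinckx, On the size of chaos via Glauber calculus in the classical mean-field dynamics, Comm. Math. Phys. 382 (2021).

\bibitem{F} A. Faggionato, Hydrodynamic limit of simple exclusion processes in symmetric random environments via duality and homogenization, arXiv:2011.11361.

\bibitem{FGW} T. Funaki, C. Gu, H. Wang, Quantitative homogenization and hydrodynamic limit of nongradient exclusion process, Comm. Pure Appl. Math. 79 (2026).

\bibitem{G} Z. Guan, Hydrodynamic limits of interacting particle systems on crystal lattices in periodic realizations, arXiv:2004.09158.

\bibitem{JM} M. Jara, O. Menezes, Non-equilibrium fluctuations of interacting particle systems, arXiv:1810.09526.

\bibitem{KOV} C. Kipnis, S. Olla, S. R. S. Varadhan, Hydrodynamics and large deviation for simple exclusion processes, Comm. Pure Appl. Math. 42 (1989).

\bibitem{KV} C. Kipnis, S. R. S. Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, Comm. Math. Phys. 104 (1986).

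\bibitem{KS} M. Kotani, T. Sunada, Standard realizations of crystal lattices via harmonic maps, Trans. Amer. Math. Soc. 353 (2001).

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, {\it Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{LS} C. Landim, S. Sethuraman, Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$, arXiv:2609.37897.

\bibitem{R} K. Ravishankar, Fluctuations from the hydrodynamical limit for the symmetric simple exclusion in $\mathbb{Z}^{d}$, Stochastic Process. Appl. 42 (1992).

\bibitem{SY} M. Shkolnikov, L. C. Yeung, Universal central limit theorem for non-exchangeable interacting diffusions, arXiv:2607.07598.

\bibitem{T} R. Tanaka, Hydrodynamic limit for weakly asymmetric simple exclusion processes in crystal lattices, Comm. Math. Phys. 315 (2012); arXiv:1105.6220.

\end{thebibliography}

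\end{document}
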